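\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\kk}{\mathfrak k}
\newcommand{\lie}{\mathfrak l}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sg}{\mathfrak s}
\newcommand{\B}{\mathcal B}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[Ricci-flat metrics on complexified homogeneous spaces]{Complete Ricci-flat K\"ahler metrics\\ on complexified homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An invariant Ricci-flat K\"ahler metric on a complexified symmetric space can be built from a monotone transport map between two infinite measures on a Weyl chamber. Complete metrics are known to exist in rank one, in rank two, and in the Hermitian case. We prove that they exist in every rank, with Euclidean volume growth, and that the same is true for the complexification of every primitive compact homogeneous space.
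\end{abstract}

\maketitle

Let $K$ be a compact connected Lie group, $L\subset K$ a closed subgroup, and $G,H$ their complexifications. The quotient $M:=G/H$ is a smooth affine variety of complex dimension $n:=\dim K/L$, diffeomorphic to the cotangent bundle of $K/L$. It carries a $G$-invariant volume form $\mu$, which is locally the squared modulus of a holomorphic $n$-form. Hence every smooth strictly plurisubharmonic solution of
\begin{equation}\label{MA}
(dd^cu)^n=\mu,\qquad dd^c=2i\partial\bar\partial,
\end{equation}
defines a Ricci-flat K\"ahler metric. The problem is to find a \emph{complete} one.

For symmetric spaces of compact type, this problem goes back to Stenzel \cite{St}, who solved it in rank one. Biquard and Gauduchon \cite{BG} gave explicit hyperk\"ahler metrics in the Hermitian case. Biquard and Delcroix \cite{BD} treated rank two by constructing a model at infinity, and Nghiem \cite{Ng} found further metrics in that rank. In arbitrary rank, Bielawski \cite{Bi} obtained Ricci-flat K\"ahler metrics, but not their completeness. A general existence result was announced in the preprint \cite{AK}; we know of no published proof, and to our knowledge the problem has remained open in rank at least three.

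The difficulty can be described in terms of mass transport. If $K/L$ is symmetric, a $K$-invariant solution of \eqref{MA} corresponds to a convex function on a Cartan subspace which is invariant under the Weyl group and, up to a constant factor, solves
\begin{equation}\label{real}
\det D^2u(x)\prod_{\alpha}\langle\alpha,\nabla u(x)\rangle^{d_\alpha}=\prod_\alpha\sinh\bigl(2\langle\alpha,x\rangle\bigr)^{d_\alpha}.
\end{equation}
Here $\alpha$ runs over the positive restricted roots, with multiplicities $d_\alpha$ (see \cite{Bi,BD}). So $\nabla u$ is a monotone transport map between unbounded convex domains, and completeness concerns its behavior at infinity.

Cordero-Erausquin and Figalli \cite{CF} studied such maps without any model at infinity. They exclude degenerations of the potential by Alexandrov estimates and by a comparison of masses: through monotonicity, a degeneration would match a cone with a set that is too small. Their theorem does not apply to \eqref{real}, where the masses are infinite and the densities vanish on the walls. However, a comparison of masses in the same spirit gives the lower bound on the potential in Step 2 below. We work directly on $M$ to:
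\begin{enumerate}
\item treat symmetric spaces of every rank;
\item treat homogeneous spaces for which no reduction such as \eqref{real} is available.
\end{enumerate}

Let $\kk,\lie$ be the Lie algebras of $K,L$. We call $K/L$ \emph{primitive} if $\lie$ is not an ideal of $\kk$ and no $\Ad(L)$-invariant subalgebra lies strictly between $\lie$ and $\kk$. A complete metric on $M$ has \emph{Euclidean volume growth} if the balls of radius $r\ge1$ about a fixed point have volume at least $cr^{2n}$, with $c>0$. We prove the following.

\begin{theo}\label{main}
Assume that $K/L$ is primitive. Then:
\begin{enumerate}
\item[(i)] Equation \eqref{MA} has a smooth, $K$-invariant, strictly plurisubharmonic solution on $M$.
\item[(ii)] Every $K$-invariant Ricci-flat K\"ahler metric on $M$ with exact K\"ahler form is complete and has Euclidean volume growth.
\end{enumerate}
\end{theo}

\begin{rem}\label{examples}
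Irreducible symmetric spaces of compact type are primitive. So are the non-symmetric compact strongly isotropy irreducible spaces \cite{Wo}, and the quotients of compact simple groups by maximal closed connected subgroups. One example is the Berger space $SO(5)/SO(3)$, for which $M$ is not a spherical variety. A maximality assumption of this kind appears in the theorem of Wang and Ziller on homogeneous Einstein metrics \cite{WZ}.
\end{rem}

\begin{rem}\label{products}
Let $K/L$ be any symmetric space of compact type, with $K$ simply connected. Let $(\kk_j,\lie_j)$ be its irreducible factors, write $K=\prod K_j$, and let $L_j$ be the normalizer of $\lie_j$ in $K_j$. Then $L$ has finite index in $\prod L_j$, so $M$ is a finite covering of the product of the complexifications of the primitive spaces $K_j/L_j$. Completeness and Euclidean volume growth pass to products and to finite coverings.
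\end{rem}

These two remarks settle the problem for symmetric spaces.

\begin{cor}
The complexification of every Riemannian symmetric space of compact type admits a complete invariant Ricci-flat K\"ahler metric with Euclidean volume growth. In particular, so does every connected complex semisimple Lie group.
\end{cor}

\begin{rem}
We make no claim of uniqueness, and we do not identify the tangent cone at infinity. In rank two, \cite{BD,Ng} give finer information on the asymptotic geometry.
\end{rem}

The proof requires some notation and a few standard facts. ``Invariant'' means $K$-invariant, and ``psh'' means plurisubharmonic.

Fix an $\Ad(K)$-invariant scalar product on $\kk$ and an orthonormal basis $(\xi_a)$. Set $\mm:=\lie^\perp$ and $o:=eH\in M$. By primitivity $\lie$ is its own normalizer, so
\begin{equation}\label{nofix}
\text{no nonzero vector of $\mm$ commutes with $\lie$.}
\end{equation}
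In particular $n\ge2$.

The space $N:=K\backslash G$ is a simply connected symmetric space of nonpositive curvature. Its geodesics are $t\mapsto Ke^{it\xi}g$, $\xi\in\kk$, and $N_0:=\{Kh:h\in H\}$ is totally geodesic (see \cite{He}). Invariant functions on $M$ are the same as $H$-invariant functions on $N$. By projecting onto $N_0$, one writes each $p=gH$ as
$$
p=ke^{iX}o,\qquad k\in K,\quad X\in\mm,\quad |X|={\rm dist}_N(Kg,N_0)=:|p|.
$$
The curves $t\mapsto ke^{itX}o$, with $t\ge0$, $X\in\mm$, $|X|=1$, will be called \emph{rays}. We set
$$
\B_t:=\{ke^{i\xi}:k\in K,\ \xi\in\kk,\ |\xi|\le t\}\subset G,\qquad B_R:=\B_Ro=\{|p|\le R\}\subset M.
$$
These sets are compact and $\B_s\B_t=\B_{s+t}$. For $s,t>0$, finitely many left translates of $\B_s$ cover $\B_t$. Since $\mu$ is $G$-invariant, this gives
\begin{equation}\label{cover}
\mu(\B_tE)\le C_{s,t}\,\mu(\B_sE)\qquad\text{for all open or compact }E\subset M.
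\end{equation}

Let $Y_\xi$ be the vector field with flow $p\mapsto e^{it\xi}p$. If $w$ is smooth, invariant and psh, then $\zeta\mapsto w(e^{\zeta\xi}p)$ is subharmonic and independent of ${\rm Re}\,\zeta$. So $w$ is convex along the flow of $Y_\xi$, that is, convex on $N$ (cf.\ \cite{AL}). The role of the monotone map is played by the moment map
$$
T^w:M\to\kk,\qquad \langle T^w,\xi\rangle=T^w_\xi:=Y_\xi w,
$$
whose norm is invariant. By \eqref{nofix} we have $T^w(o)=0$. Hence $w$ is nondecreasing along rays, and its derivative $\partial_rw$ along them satisfies
\begin{equation}\label{radial}
0\le w(p)-w(o)\le|p|\,\partial_rw(p)\le|p|\,|T^w(p)|.
\end{equation}
This also holds when $w$ is only defined on a sublevel set of an invariant psh function. If $w$ is strictly psh, Cartan's formula applied to the invariant form $d^cw=-dw\circ J$ gives
\begin{equation}\label{moment}
\nabla T^w_\xi=Y_\xi\qquad\text{in the metric }dd^cw(\cdot,J\cdot).
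\end{equation}
The Laplacian of this metric is $\Delta f={\rm tr}_{dd^cw}\,dd^cf$, so that $\Delta w=n$.

We use two kinds of reference functions. First, take a closed equivariant algebraic embedding $z$ of $M$ in a representation of $G$ on which $K$ is unitary, and set $\chi:=\log(1+|z|^2)$. This function is invariant and strictly psh, hence strictly convex along rays. Since the projective closure of $M$ has finite volume, we have
\begin{equation}\label{chi}
0\le\chi(p)\le C(1+|p|),\qquad \partial_r\chi(p)\ge c>0\ \text{ if }|p|\ge1,\qquad\int_M(dd^c\chi)^n<\infty.
\end{equation}
Second, let $V$ be a nontrivial irreducible unitary representation of $K$, extended holomorphically to $G$, and let $v\in V$ be a unit vector fixed by $L$. Let $\ell_V$ be the largest operator norm on $V$ of a unit vector of $\kk$, and set
$$
b_v(gH):=\ell_V^{-1}\log\|gv\|.
$$
This function is smooth, invariant and psh. It vanishes at $o$ and is $1$-Lipschitz on $N$. We prove in the appendix that there is $\theta\in(0,1]$, \emph{independent of $V$ and $v$}, with
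\begin{equation}\label{growth}
b_v(p)\ge\theta|p|\qquad\text{if }|p|\ge1,
\end{equation}
and also that
\begin{equation}\label{balls}
ce^{cR}\le\mu(B_R)\le Ce^{CR}\qquad\text{if }R\ge1.
\end{equation}

Finally, we recall four results from complex analysis.
\begin{enumerate}
\item[(F1)] \emph{Comparison principle} \cite{BT}. If $w_1,w_2$ are smooth and psh on an open set in which $U:=\{w_1<w_2\}$ is relatively compact, then $\int_U(dd^cw_2)^n\le\int_U(dd^cw_1)^n$.
\item[(F2)] \emph{Dirichlet problem} \cite{CKNS,GL}. Let $S=\{\varrho<0\}\Subset M$, where $\varrho$ is smooth and strictly psh near $\overline S$ and $d\varrho\neq0$ on $\partial S$. For every positive $f\in C^\infty(\overline S)$ there is a unique strictly psh $\psi\in C^\infty(\overline S)$ with $(dd^c\psi)^n=f\mu$ and $\psi|_{\partial S}=0$. By uniqueness, $\psi$ is invariant if $S$ and $f$ are.
\item[(F3)] \emph{Interior estimates} (\cite{Wa} and Schauder theory). If a smooth solution of \eqref{MA} on an open set satisfies $|u|\le C$ and $C^{-1}dd^c\chi\le dd^cu\le C\,dd^c\chi$, then its derivatives of every order are bounded on compact subsets in terms of $C$.
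\item[(F4)] \emph{Hulls} \cite[Section 5.2]{Ho}. Let $D$ be $M$ or a set $\{\chi<j\}$, and let $E\subset D$ be compact. If $|f(q)|\le\max_E|f|$ for all regular functions $f$ on $M$, then $q\in D$ and $w(q)\le\max_Ew$ for all smooth psh $w$ on $D$. (Indeed $D$ is Stein and Runge, regular functions are dense in $\mathcal O(M)$, and holomorphic and psh hulls agree on Stein manifolds.)
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
In the first three steps, $D$ is either $M$ or $\{\chi<j\}$, and $u$ is a smooth, invariant, strictly psh solution of \eqref{MA} in $D$ with $u(o)=0$. The constants $c,C>0$ in these steps do not depend on $D$ or $u$. We write $T:=T^u$, and we call $S_h:=\{p\in D:u(p)<h\}$ the \emph{sections} of $u$. Gradients, norms and Laplacians refer to the metric defined by $u$.

By \eqref{radial}, $u\ge0$, and $du\ne0$ wherever $u>0$. Convexity gives
\begin{equation}\label{lip}
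|T(p)|\le\frac1t\max_{\B_tp}u\qquad\text{if }\B_tp\subset D.
\end{equation}

\medskip\noindent
{\it - Step 1: sections contain cones.}
Let $(p_s)_{s\ge0}$ be a ray, and let $t\ge1$ be such that $p_t\in D$. We claim that, for $0\le s\le t$,
\begin{equation}\label{cone}
q\in\B_{\theta(t-s)}p_s\qquad\Longrightarrow\qquad q\in D\ \text{ and }\ u(q)\le u(p_t).
\end{equation}
By convexity and \eqref{growth},
$$
b_v(p_t)-b_v(p_s)\ge\frac{t-s}{t}\,b_v(p_t)\ge\theta(t-s).
$$
As $b_v$ is $1$-Lipschitz, it follows that $b_v(q)\le b_v(p_t)$ for every $V$ and $v$.

To pass from $b_v$ to $u$ we use Fourier expansions, in the spirit of Lassalle \cite{La}. A regular function on $M$ is a finite sum $f(gH)=\sum_{V,j}\langle gv_{V,j},e_{V,j}\rangle$. Here $V$ runs over inequivalent irreducible representations, $(e_{V,j})_j$ is an orthonormal basis of $V$, and the vectors $v_{V,j}\in V$ are fixed by $L$. Schur's orthogonality relations give
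$$
\int_K|f(kgH)|^2\,dk=\sum_{V,j}\frac{\|gv_{V,j}\|^2}{\dim V}.
$$
Therefore $\int_K|f(kq)|^2dk\le\int_K|f(kp_t)|^2dk$. We apply this to the powers $f^m$, take $2m$-th roots, and let $m\to\infty$. This gives $|f(q)|\le\max_{Kp_t}|f|$, and \eqref{cone} follows from (F4).

\medskip\noindent
{\it - Step 2: comparison of masses.}
We first prove that
\begin{equation}\label{lower}
u(p)\ge ce^{c|p|}-C\qquad\text{for all }p\in D.
\end{equation}
We may assume that $R:=|p|$ is large. Set $h:=u(p)$. By \eqref{cone} with $s=0$, we have $B_{\theta R}\subset D$ and $0\le u\le h$ in $B_{\theta R}$. In particular $h>0$. By \eqref{chi} we can choose $r=cR$ so that $a:=1+\max_{B_r}\chi$ satisfies $\chi\ge a+2$ on $\{|q|=\theta R\}$. Then the set
$$
\{q:\ |q|<\theta R,\ \ h(\chi(q)-a)<u(q)\}
$$
contains $B_r$ and is relatively compact in $\{|q|<\theta R\}$. By (F1),
$$
\mu(B_r)\le h^n\int_M(dd^c\chi)^n.
$$
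Now \eqref{lower} follows from \eqref{balls}.

Next we prove an Alexandrov estimate. Assume that $B_2\subset S_h\subset B_R\subset D$, and let $\psi\in C^\infty(\overline{S_h})$ be invariant, psh, and zero on $\partial S_h$. Then
\begin{equation}\label{Alex}
\max_{\overline{S_h}}|\psi|^n\le CR^n\int_{S_h}(dd^c\psi)^n.
\end{equation}
Indeed, $\psi\le0$, and its minimum $-a$ is attained at $o$. We may assume $a>0$. Convexity along rays gives $\psi\le-a/2$ in $B_1$. The function
$$
w:=\frac a8\Bigl(\frac{\chi}{\max_{B_R}\chi}-2\Bigr)
$$
takes values in $[-a/4,-a/8]$ on $S_h$, so $B_1\subset\{\psi<w\}\Subset S_h$. By (F1) and \eqref{chi}, the integral in \eqref{Alex} is at least $\int_{B_1}(dd^cw)^n\ge c(a/R)^n$, as desired. (Both comparisons with $\chi$ are of the type used by Alexander and Taylor \cite{AT}.)

As a consequence,
\begin{equation}\label{upper}
\max_{B_r}u\le Ce^{Cr}\qquad\text{if }r\ge2\text{ and }B_{(r+1)/\theta}\subset D.
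\end{equation}
To see this, set $R:=(r+1)/\theta$ and $h:=\min_{|p|=R}u$. Then $S_h\subset B_R$. By \eqref{cone} we have $u\le h$ in $B_{r+1}$, so $B_r\subset S_h$ by convexity. Applying \eqref{Alex} to $u-h$ gives $h^n\le CR^n\mu(B_R)$, and we conclude by \eqref{balls}.

\medskip\noindent
{\it - Step 3: a second order estimate.}
Consider the invariant function
$$
P:=\sum_a|Y_{\xi_a}|^2=\sum_aY_{\xi_a}Y_{\xi_a}u,
$$
where the equality comes from \eqref{moment}. We claim that, if $B_2\subset S_h$ and $S_{3h}\subset B_R\subset D$, then
\begin{equation}\label{Pog}
\sup_{S_h}P\le\frac{CR^n}{h^{n+1}}\int_{S_{3h}}|T|^2\,d\mu.
\end{equation}
This is an integral version of Pogorelov's estimate \cite{Po}.

Since $G$ preserves $\mu$, \eqref{moment} shows that $T_\xi$ is harmonic. Its Hessian $\nabla Y_\xi$ commutes with $J$, because the flow of $Y_\xi$ is holomorphic. So its eigenvalues are $\lambda_1,\lambda_1,\dots,\lambda_n,\lambda_n$ with $\sum_j\lambda_j=0$, and $\lambda:=\max_j|\lambda_j|$ satisfies $\sum_j\lambda_j^2\ge\frac n{n-1}\lambda^2$. The metric is Ricci-flat, hence Bochner's formula gives
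$$
\Delta|Y_\xi|^2=4\sum_j\lambda_j^2\ge\frac{4n}{n-1}\lambda^2,\qquad\text{while}\qquad\bigl|\nabla|Y_\xi|^2\bigr|\le2\lambda|Y_\xi|.
$$
Summing over the basis and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{Kato}
|\nabla P|^2\le\frac{n-1}{n}\,P\Delta P.
\end{equation}
In $S_{2h}$, set $\eta:=2h-u$ and $w:=\eta^nP$. Since $\Delta\eta=-n$,
$$
\Delta w=\eta^n\Delta P+2n\eta^{n-1}\langle\nabla\eta,\nabla P\rangle+n(n-1)\eta^{n-2}|\nabla\eta|^2P-n^2\eta^{n-1}P.
$$
By \eqref{Kato}, the second term is at most twice the geometric mean of the first and the third in absolute value. Thus
$$
\Delta w\ge-n^2\eta^{n-1}P.
$$

We now compare $w$ with the solution of an auxiliary Monge--Amp\`ere equation, a device used for instance in \cite{BlD,GPT}. Given $\varepsilon>0$, let $\psi$ be given by (F2) in $S_{2h}$ with $f=(n\eta^{n-1}P+\varepsilon)^n$. The arithmetic-geometric mean inequality gives $\Delta\psi\ge nf^{1/n}\ge n^2\eta^{n-1}P$. So $w+\psi$ is subharmonic and vanishes on $\partial S_{2h}$, whence $w\le-\psi$. We apply \eqref{Alex} to $\psi$ and let $\varepsilon\to0$:
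$$
(\max w)^n\le CR^n\int_{S_{2h}}\eta^{n(n-1)}P^n\,d\mu\le CR^n(\max w)^{n-1}\int_{S_{2h}}P\,d\mu.
$$
Since $\eta\ge h$ in $S_h$, this yields $h^n\sup_{S_h}P\le CR^n\int_{S_{2h}}P\,d\mu$. Finally, the fields $Y_\xi$ are divergence free, so
$$
h\int_{S_{2h}}P\,d\mu\le\sum_a\int_{S_{3h}}(3h-u)\,Y_{\xi_a}Y_{\xi_a}u\,d\mu=\int_{S_{3h}}|T|^2\,d\mu.
$$
This proves \eqref{Pog}.

\medskip\noindent
{\it - Step 4: existence.}
For large $j$, (F2) provides an invariant solution $u_j$ of \eqref{MA} in $\{\chi<j\}$. We add a constant so that $u_j(o)=0$. By \eqref{upper} and \eqref{lip}, $u_j$ and $T^{u_j}$ are bounded on each compact set, uniformly for large $j$.

Fix $r\ge2$. By \eqref{upper} and \eqref{lower} there are $h$ and $R$ such that the sections of $u_j$ satisfy $B_r\subset S_h$ and $S_{3h}\subset B_R$ for all large $j$. Then \eqref{Pog} bounds $P$ in $B_r$, uniformly in $j$. The vectors $Y_{\xi_a}$ and $JY_{\xi_a}$ span every tangent space, because $G$ is transitive. Hence $dd^cu_j\le C_r\,dd^c\chi$ in $B_r$, and \eqref{MA} gives a similar bound from below. By (F3), a subsequence of $u_j$ converges smoothly on compact sets to a strictly psh solution on $M$. This proves (i).

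\medskip\noindent
{\it - Step 5: the transport condition.}
Let $\omega$ be the K\"ahler form of a metric as in (ii). Since $M$ is Stein, $\omega=dd^cu$ for a smooth function $u$. By averaging we may take $u$ invariant, with $u(o)=0$. The function $\log(\omega^n/\mu)$ is invariant and pluriharmonic, so it is constant by \eqref{radial}. After scaling the metric, $u$ solves \eqref{MA}, and Steps 1--3 apply with $D=M$. From now on, constants may depend on $u$.

By \eqref{radial} and \eqref{lower}, $|T|$ is proper. By \eqref{moment}, the vector field $Z:=\nabla u$ satisfies
$$
ZT_\xi=\langle\nabla u,Y_\xi\rangle=T_\xi,\qquad{\rm div}\,Z=n.
$$
So its flow $\Psi_s$ exists for all times, multiplies $T$ by $e^s$, and multiplies volumes by $e^{ns}$. Therefore
\begin{equation}\label{transport}
\mu(\{|T|\le\tau\})=c_0\tau^n\qquad\text{for all }\tau>0,
\end{equation}
where $0<c_0<\infty$. For symmetric spaces, this expresses the homogeneity of the target measure in \eqref{real}.

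We deduce that, for large $h$,
\begin{equation}\label{L1}
\mu(\B_1S_h)\le Ch^n\qquad\text{and}\qquad\int_{S_h}|T|\,d\mu\le Ch^{n+1}.
\end{equation}
Consider the open set $E:=\{q:\B_\theta q\subset S_h\}$. It contains $o$ when $h$ is large. By \eqref{cone}, it contains $p_{t-1}$ whenever $p_t\in S_h$ and $t\ge1$. Hence $S_h\subset\B_1E$. On the other hand, \eqref{lip} gives $|T|\le2h/\theta$ in $\B_{\theta/2}E$. By \eqref{cover} and \eqref{transport},
$$
\mu(\B_1S_h)\le\mu(\B_2E)\le C\mu(\B_{\theta/2}E)\le Ch^n.
$$
For the second inequality, set $F:=\min(u,h)$ and let $|\xi|=1$. By convexity, the total variation of $F$ along any flow line of $Y_\xi$ is at most $2h$. Since this flow preserves $\mu$,
$$
\int_{S_h}|T_\xi|\,d\mu=\int_M\int_0^1|Y_\xi F|(e^{it\xi}p)\,dt\,d\mu(p)\le2h\,\mu(\B_1S_h).
$$
Summing over the basis completes the proof of \eqref{L1}.

\medskip\noindent
{\it - Step 6: completeness.}
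Set $A(h):=\sup_{S_h}|T|$ and $\Pi(h):=\sup_{S_h}P$, with $h$ large. By \eqref{lower}, $S_h\subset B_{C\log h}$. So \eqref{Pog} and \eqref{L1} give
\begin{equation}\label{PA}
\Pi(h)\le C(\log h)^nA(3h).
\end{equation}
In the other direction, we have
\begin{equation}\label{AP}
A(h)^2\le2h\,\Pi(h).
\end{equation}
Indeed, let $p\in S_h$ with $T(p)\ne0$, and set $\xi:=-T(p)/|T(p)|$ and $\varphi(t):=u(e^{it\xi}p)$. Then $\varphi'(0)=-|T(p)|$. As long as $\varphi'\le0$ the curve stays in $S_h$, where $\varphi''=|Y_\xi|^2\le\Pi(h)$. This lasts at least until $t_0:=|T(p)|/\Pi(h)$. Thus $0\le\varphi(t_0)\le h-|T(p)|^2/(2\Pi(h))$, which gives \eqref{AP}.

By \eqref{lower}, \eqref{upper} and \eqref{lip}, the number
$$
\gamma:=\limsup_{h\to\infty}\frac{\log A(h)}{\log h}
$$
is finite. Combining \eqref{PA} and \eqref{AP} we obtain $2\gamma\le1+\gamma$, so $\gamma\le1$. Then \eqref{PA} shows that $P\le u^{3/2}$ outside a compact set. Also $u\le|p|\,|T|\le C|T|\log u$ there, by \eqref{radial} and \eqref{lower}. It follows that $P\le C(1+|T|^2)$ on $M$. By \eqref{moment},
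$$
\bigl|\nabla\log(1+|T|^2)\bigr|\le\frac{2|T|\sqrt P}{1+|T|^2}\le C.
$$
So $M$ carries a proper Lipschitz function, and the metric is complete.

\medskip\noindent
{\it - Step 7: volume growth.}
Let $\Phi(\tau)$ be the $\mu$-average of $u$ over $\{|T|\le\tau\}$. By \eqref{radial} and \eqref{lower}, $\Phi(\tau)\le C\tau\log\tau$ for $\tau\ge2$. We claim that the logarithm can be removed on average:
\begin{equation}\label{energy}
\int_1^\Lambda\frac{\Phi(\tau)}{\tau^2}\,d\tau\le C\log\Lambda\qquad\text{for }\Lambda\ge2.
\end{equation}
We use a weighted Monge--Amp\`ere energy, like the one in \cite{BW} for torus actions. By \eqref{chi} we can fix a multiple $\chi_1$ of $\chi$ with $\partial_r\chi_1>2$ on $\{|p|\ge1\}$. Let $f\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<s\le1$ and $0\le t\le1$, set
$$
w:=su+t\chi_1,\qquad\mathscr M_{s,t}:=f(|T^w|)\,(dd^cw)^n.
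$$
Since $|T^w|\ge s\,\partial_ru+t\,\partial_r\chi_1$, it follows from \eqref{radial} and \eqref{lower} that
\begin{equation}\label{support}
{\rm supp}\,\mathscr M_{s,t}\subset B_{C\log(2/s)},\qquad{\rm supp}\,\mathscr M_{s,1}\subset B_1.
\end{equation}

Let a dot denote the derivative in $s$ or in $t$, and compute for a moment in the metric defined by $w$. By \eqref{moment}, $\dot T^w_\xi=Y_\xi\dot w=\langle\nabla T^w_\xi,\nabla\dot w\rangle$. Hence
$$
\dot{\mathscr M}_{s,t}={\rm div}\bigl(f(|T^w|)\nabla\dot w\bigr)\,(dd^cw)^n.
$$
So the total mass of $\mathscr M_{s,t}$ is constant, and
$$
\partial_t\int u\,d\mathscr M_{s,t}=-\int\langle\nabla u,\nabla\chi_1\rangle\,d\mathscr M_{s,t}=\partial_s\int\chi_1\,d\mathscr M_{s,t}.
$$
We integrate this identity over $[1/\Lambda,1]\times[0,1]$. Using $\chi_1\ge0$, and then \eqref{support} and \eqref{chi}, we get
$$
\int_{1/\Lambda}^1\int u\,d\mathscr M_{s,0}\,ds\le\int_{1/\Lambda}^1\int u\,d\mathscr M_{s,1}\,ds+\int_0^1\int\chi_1\,d\mathscr M_{1/\Lambda,t}\,dt\le C\log\Lambda.
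$$
By \eqref{transport}, $\int u\,d\mathscr M_{s,0}\ge c_0\Phi(1/s)$. This proves \eqref{energy}.

We return to the metric defined by $u$. Let $\delta(\tau)$ be the average over $\{|T|\le\tau\}$ of the Riemannian distance to $o$. The average of a function $F$ over this set equals the average of $F\circ\Psi_{\log\tau}$ over $\{|T|\le1\}$. Therefore $\tau\Phi'(\tau)$ is the average of $|Z|^2$ over $\{|T|\le\tau\}$. Likewise $\delta$ is locally Lipschitz, and $\tau\delta'(\tau)$ is at most the average of $|Z|$. Thus
$$
\delta'\le\sqrt{\Phi'/\tau}\le\frac{1+\Phi'}{2\sqrt\tau}.
$$
Two integrations by parts and \eqref{energy} give
$$
\int_1^\Lambda\frac{\delta(\tau)}{\tau^{3/2}}\,d\tau
\le2\delta(1)+\int_1^\Lambda\frac{1+\Phi'}{\tau}\,d\tau
\le2\delta(1)+\log\Lambda+\frac{\Phi(\Lambda)}\Lambda+\int_1^\Lambda\frac{\Phi}{\tau^2}\,d\tau\le C\log\Lambda.
$$
Hence $\delta(\tau_j)\le C\sqrt{\tau_j}$ along a sequence $\tau_j\to\infty$. By Chebyshev's inequality and \eqref{transport}, the geodesic ball of center $o$ and radius $2C\sqrt{\tau_j}$ has $\mu$-measure at least $c_0\tau_j^n/2$. The metric is complete and Ricci-flat, so by the Bishop--Gromov theorem the volume of the ball of radius $r$, divided by $r^{2n}$, is nonincreasing in $r$. This ratio is therefore bounded below by a positive constant, which proves (ii).
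\end{proof}

\begin{rem}
Primitivity entered the proof only through \eqref{nofix}, \eqref{growth} and \eqref{balls}. Some assumption is needed: if $K/L$ is a torus, the flat invariant metrics on $M$ do not have Euclidean volume growth. Also, \eqref{growth} fails for products, which is why these were treated separately in Remark \ref{products}.
\end{rem}

\appendix
\section{Two growth estimates}

This appendix contains the proofs of \eqref{growth} and \eqref{balls}.

Let $\mathcal F$ be the closure of the family of all functions $b_v$ under locally uniform convergence. It is compact. Its elements, seen on $N$, are nonnegative, convex, $1$-Lipschitz and $H$-invariant, and they vanish on $N_0$. We shall show that they vanish nowhere else. Then $\theta:=\min\{b(p):b\in\mathcal F,\ |p|=1\}$ is positive, and \eqref{growth} follows by convexity along rays.

First, no $b\in\mathcal F$ vanishes in a neighborhood of $o$. Indeed, the Casimir operator $-\sum_a\xi_a^2$ acts on $V$ as a scalar which is at least $\ell_V^2$. Since $\lie v=0$, there is a unit vector $X\in\mm$ with $\|Xv\|^2\ge\ell_V^2/n$. Let $\sigma$ be the spectral measure of the Hermitian operator $iX$ at $v$. The function $s\mapsto\cosh\sqrt s$ is convex, so
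$$
\frac{\|e^{itX}v\|^2+\|e^{-itX}v\|^2}{2}=\int\cosh(2ts)\,d\sigma(s)\ge\cosh\frac{2t\ell_V}{\sqrt n}.
$$
The weights of $K$ form a lattice, hence $\ell_V\ge\ell_0>0$ for all nontrivial $V$. As $s\mapsto s^{-1}\log\cosh s$ is increasing,
$$
\max_{B_t}b_v\ge\frac1{2\ell_0}\log\cosh\frac{2t\ell_0}{\sqrt n}>0\qquad\text{for all }t>0.
$$
This bound passes to every element of $\mathcal F$.

Now let $b\in\mathcal F$, and assume that the closed convex set $\Sigma:=\{b=0\}\subset N$ is larger than $N_0$. A closed convex set is the closure of a connected totally geodesic submanifold \cite[Theorem 1.6]{CG}. Since $N$ is symmetric, this submanifold is an open subset of a complete totally geodesic one. The latter contains $N_0$ and is $L$-invariant. By \cite[Chapter IV, Theorem 7.2]{He} it has the form $K\exp(i\sg)$, where
$$
\sg=\lie\oplus\mm_1,\qquad 0\ne\mm_1\subset\mm,\qquad[[\sg,\sg],\sg]\subset\sg,
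$$
and $\mm_1$ is $\Ad(L)$-invariant. By \eqref{nofix}, $\mm_1=[\lie,\mm_1]\subset[\sg,\sg]$, so $[\mm_1,\mm_1]\subset\sg$. Hence $\sg$ is a subalgebra, and $\sg=\kk$ by primitivity. In other words, $\Sigma$ has an interior point. By $H$-invariance we may take it of the form $Ke^{iX}$ with $X\in\mm$.

We showed above that the base point of $N$ is not interior to $\Sigma$. So $\Sigma$ has a supporting direction there: there is a unit vector $\nu\in\kk$ such that $\langle\nu,\xi\rangle\le0$ whenever $Ke^{i\xi}\in\Sigma$. (Take a limit of the directions from $\Sigma$ to exterior points tending to the base point.) The inequality is strict at interior points, so $\langle\nu,\Ad(l)X\rangle<0$ for all $l\in L$. But $\int_L\Ad(l)X\,dl=0$ by \eqref{nofix}. This contradiction proves \eqref{growth}.

\smallskip

We turn to \eqref{balls}. By \eqref{cover} with $E=B_{R-1}$ we have $\mu(B_{R+1})\le C\mu(B_R)$, which gives the upper bound.

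For the lower bound, fix one pair $(V,v)$, which exists by the Peter--Weyl theorem. Then $\dim V>1$. Otherwise $\kk$ would act trivially, since $\lie v=0$ and $\mm=[\lie,\mm]$. So $\kk$ has no common eigenvector in $V$. Now $Y_\xi Y_\xi\log\|gv\|$ is twice the variance of the spectral measure of $i\xi$ at the unit vector $gv/\|gv\|$. By compactness of the unit sphere of $V$,
$$
\sum_aY_{\xi_a}Y_{\xi_a}b_v\ge c>0\qquad\text{on }M.
$$
We multiply by $F(p):=\min\{1,(R+1-|p|)_+\}$ and integrate by parts. Since $|Y_{\xi_a}F|\le1$ and $|Y_{\xi_a}b_v|\le1$, we obtain
$$
c\,\mu(B_R)\le\dim K\cdot\mu(B_{R+1}\setminus B_R).
$$
Iterating this inequality gives the lower bound in \eqref{balls}.

\end{document}
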